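\documentclass{amsart}
\usepackage{amsthm,amssymb}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\eps}{\epsilon}
\newcommand{\area}{\operatorname{area}}
\newcommand{\length}{\operatorname{length}}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\renewcommand{\thesubsection}{\thetheorem}

\title{Genus-two helicoids with small twist angles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We show that handles can be added periodically to the helicoid, keeping it embedded, at every twist angle less than $\pi$. The existence theorem of Hoffman and White~\cite{HW08} covers the twist angles greater than $\pi$.

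We first fix notation. Let $X$, $Y$, $Z$ be the coordinate axes, let $r$ be the distance to $Z$, and let $\rho_L$ be the half-turn about a line $L$. Let $H$ be the helicoid parametrized by
\[
 P(u,v)=(u\cos v,\,u\sin v,\,v),
\]
and let $\sigma_s$ be rotation about $Z$ through the angle $s$ followed by translation by $(0,0,s)$. We call a connected, properly immersed minimal surface $N\subset\RR^3$ a {\em periodic genus-$g$ helicoid} if
\begin{enumerate}
\item there is a smallest $h=h(N)>0$ for which $\sigma_{2h}N=N$,
\item $N/\sigma_{2h}$ is conformally a compact surface of genus $g$ with two punctures, and
\item $N/\sigma_{2h}$ is asymptotic to $H/\sigma_{2h}$ as $r\to\infty$.
\end{enumerate}
Its {\em twist angle} is $2h$. We write $X_n=\sigma_{nh}X$ for $n\in\ZZ$.

The main theorem of~\cite{HW08} gives an embedded genus-one helicoid for each $h>\pi/2$. Hoffman and White also found an obstruction, valid in every genus, to going further. By~\cite[Theorem~3.5]{HW09}, if $h\le\pi/2$, then $H$ is the only properly immersed, $\sigma_{2h}$-invariant minimal surface that is asymptotic to $H$ and that meets some horizontal plane in exactly a line. Without that last hypothesis, the threshold disappears:

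\begin{theorem}\label{thm:first}
For every $h\in(0,\pi/2)$, there is an embedded periodic genus-two helicoid $N$ with $h(N)=h$. It contains all the lines $X_n$.
\end{theorem}

Thus every positive number other than $\pi$ is the twist angle of an embedded helicoid of genus one or two. Theorem~\ref{thm:first} follows from the existence of two kinds of examples.

\begin{theorem}\label{thm:second}
In each of the following cases, there is an embedded periodic genus-two helicoid $N$ with $h(N)=h$ and with the stated intersection $N\cap H$.
\begin{enumerate}
\item[(A)] If $0<h<\pi/2$ and $\pi/h$ is not an even integer: $N\cap H=Z\cup\bigcup_nX_n$.
\item[(B)] If $0<h<\pi/3$ and $\pi/h$ is not an odd integer: $N\cap H=\bigcup_nX_n$.
\end{enumerate}
\end{theorem}

The values $h=\pi/4,\pi/6,\dots$ omitted by (A) are covered by (B). The surfaces in (A) have all the symmetries of those in~\cite{HW08}. The surfaces in (B) do not contain the axis. Both kinds exist when $h<\pi/3$ and $\pi/h\notin\ZZ$.

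Among surfaces containing $X$, the genus cannot be lowered:

\begin{theorem}\label{thm:third}
If an embedded periodic genus-one helicoid $N$ contains $X$, then $h(N)>\pi/2$.
\end{theorem}

We do not decide whether $h(N)=\pi/2$ occurs in some genus, or whether Theorem~\ref{thm:third} holds without the line. The value $\pi/2$ is no exception if one does not insist on the smallest period. Indeed, if $h/j<\pi/2$, then the surface of Theorem~\ref{thm:first} with $h(N)=h/j$ has genus $2j$ and two ends in $\RR^3/\sigma_{2h}$.

The first periodic genus-one helicoid, with $h=\pi$, is due to Hoffman, Karcher and Wei~\cite{HKW}. Weber, Hoffman and Wolf~\cite{WHW} constructed the screw-motion family and an embedded nonperiodic limit. Hoffman, Traizet and White~\cite{HTW} constructed nonperiodic helicoids of every genus. Ji, Liu, Xie and Yang~\cite{JLXY} have recently proved uniqueness of the symmetric nonperiodic example of genus one. Screw-motion invariant surfaces of higher genus were obtained by gluing helicoids by Traizet and Weber~\cite{TW}, Freese~\cite{F}, and Chen and Freese~\cite{CF}. Gluing allows configurations with extra rotational symmetry, and hence shorter periods. However, it only produces surfaces near a degenerate limit, and it does not reach a prescribed twist angle.

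Our plan of proof comes from~\cite{HW08}: work on one side of $H$, choose an innermost solution of a Plateau problem, and use a catenoid to keep the handles from escaping. The parity argument goes back to Tomi and Tromba~\cite{TT} and White~\cite{W89}. The use of fixed points of a half-turn to follow several handles is from~\cite{HTW}. The new ingredients are Plateau problems whose solutions wrap around $\RR^3/\sigma_{2h}$, and Lemma~\ref{loops}, which shows that this wrapping prevents necks from forming.

\section{Outline of the construction}

\stepcounter{theorem}\subsection{The boundary curves}\label{s:curves}

Fix one of the cases (A), (B) of Theorem~\ref{thm:second}, and fix $h$ as in that case. All constants may depend on $h$. Let $E=\RR^3/\sigma_{2h}$. We use the same letter for a subset of $\RR^3$ and for its image in $E$ when no confusion can result.

Let $H^+$ be the side of $H$ containing the positive $y$-axis. On $\overline{H^+}\setminus Z$ in $\RR^3$, the polar angle has a continuous branch $\theta$ with
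\[
 \theta-\pi\le z\le\theta .
\]
At $P(u,v)$, it equals $v$ if $u>0$ and $v+\pi$ if $u<0$.

Define $Q\subset E$ and heights $z_j$ as follows:
\begin{align*}
\text{(A)}\quad &Q=P\bigl([0,\infty)\times[0,h]\bigr)\cup P\bigl((-\infty,0]\times[-h,0]\bigr), & z_j&=jh;\\
\text{(B)}\quad &Q=P\bigl(\RR\times[0,h]\bigr), & z_j&=(j+\tfrac12)h.
\end{align*}
Let $Y_j=\sigma_{z_j}Y$. The half-turn about $Y_j$ takes $P(u,v)$ to $P(-u,2z_j-v)$. All these half-turns induce the same involution $\rho$ of $E$. It preserves $H^+$ and $Q$, commutes with $\rho_X$, and has fixed set $Y_0\cup Y_1$. The arithmetic hypothesis on $\pi/h$ says, in either case, that
\begin{equation}\label{e:arith}
 z_j\pm\pi/2\notin h\ZZ \qquad (j\in\ZZ).
\end{equation}

For large $R$, let $Q_R$ be $Q\cap\{r\le R\}$ with its four outer corners rounded off, $\rho$-invariantly and at unit scale. We arrange that $\partial Q_R$ leaves the lines $X_n$ at $r=R-1$, and that the rounding has derivative bounds independent of $R$. In case (B), $Q_R$ is a smooth disk. In case (A), it consists of two disks that touch at two {\em vertices}, the images of $(0,0,0)$ and $(0,0,h)$.

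\begin{definition}\label{def:span}
An {\em admissible domain} is a smooth, compact, $\rho$-invariant, strictly stable domain $\Omega\subset H/\sigma_{2h}$ that is
\begin{enumerate}
\item[(A)] an annulus containing $Z$ in its interior, or
\item[(B)] a disk contained in $Q$.
\end{enumerate}
A {\em spanning surface} for $\Omega$ is a smooth, compact, embedded, $\rho$-invariant minimal surface $S\subset E$ such that
\begin{enumerate}
\item $\partial S=\partial\Omega$, and the interior of $S$ lies in $H^+$,
\item $S$ is an annulus in case (A) and a torus with one hole in case (B), and
\item $\pi_1(S)\to\pi_1(E)\cong\ZZ$ is onto.
\end{enumerate}
We denote by $W(S)$ the compact region bounded by $S\cup\Omega$.
\end{definition}

In case (B) strict stability is automatic, since a piece of $H$ of height less than $\pi$ is a graph over a vertical plane.

Because $\rho$ preserves $W(S)$, it preserves the orientation of $S$. In case (A) it interchanges the two boundary curves. Hence $\rho$ has exactly two fixed points on $S$ in case (A), and exactly three in case (B). At each of them, $S$ is orthogonal to $Y_0$ or $Y_1$.

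We will find a spanning surface $S_R$ for $Q_R$ in case (B), and a limit $S_R$ of spanning surfaces in case (A). The union $S_R\cup\rho_XS_R$ will have genus two. We then let $R\to\infty$.

\stepcounter{theorem}\subsection{Catenoidal barriers}\label{s:barriers}

Let $q\in H^+$ be a point with $z=\theta-\pi/2$. Consider the catenoid with center $q$, vertical axis, and waist radius $1$. If $r(q)$ is large, then near $q$ the region $H^+$ is close to the slab $|z-z(q)|<\pi/2$. So the catenoid contains a compact annulus $A(q)$ around its waist, with interior in $H^+$, that meets $H$ transversely along $\partial A(q)$. We call $A(q)$ a {\em barrier}. Since $\cosh(\pi/2)<3$, it lies within horizontal distance $3$ of $q$. Together with two small disks in $H$, its {\em feet}, it bounds a ball $\hat A(q)$.

By~\eqref{e:arith}, exactly one $j\in\{0,1\}$ satisfies $z_j+\pi/2\in(0,h)+2h\ZZ$. For that $j$, let $A_R$ be the barrier centered at the point of $Y_j\cap H^+$ with $r=R-10$. For large $R$ it is embedded in $E$, it is $\rho$-invariant, and its feet lie in the interior of $Q_R$.

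\stepcounter{theorem}\subsection{How topology could be lost}

There are three dangers. First, a handle could follow the boundary out to infinity. We prevent this by choosing $S_R$ to meet $A_R$. Second, a handle could become a small or distant neck joining two sheets. This is excluded by condition~(3) of Definition~\ref{def:span}, together with $h<\pi/3$ in case (B). Third, in case (A) a handle could collapse into a vertex. This is excluded by $h<\pi/2$.

\stepcounter{theorem}\subsection{Standard facts}\label{s:facts}

We use the following repeatedly.
\begin{enumerate}
\item[(F1)] On a minimal surface in $E$, $\Delta r^2\ge2$. So $r$ has no interior maximum, and a compact minimal surface $T$ satisfies
\[
 \area(T)\le(\max\nolimits_{\partial T}r)\length(\partial T).
\]
\item[(F2)] A compact, strictly stable domain $\Omega\subset H/\sigma_{2h}$ has a neighborhood $U$ in $E$ such that every compact minimal surface in $U$ with boundary in $\Omega$ lies in $H$. This is~\cite[Corollary~A.4]{HW08}, applied to a slightly larger domain; the proof is the same in $E$ as in $\RR^3$.
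\item[(F3)] A connected, complete, embedded minimal surface in $\RR^3$ with bounded curvature is proper~\cite{R}.
\end{enumerate}

\section{Short loops and curvature estimates}

We begin by showing that a surface in $H^+$ cannot reach an isolated boundary curve far from the axis.

\begin{lemma}\label{sweep}
Given $d>0$ and $\delta\in(0,1)$, there is an $r_1$ with the following property. Let $T\subset\RR^3$ be a connected, properly embedded minimal surface with interior in $H^+$, on which $r$ is bounded. Suppose that $\partial T=c\cup\Gamma$, where $c$ is a closed curve of length at most $d$ through a point $p\in H^+$, the set $\Gamma$ is nonempty, and $|\theta-\theta(p)|\ge\delta$ on $\Gamma\setminus Z$. Then $r(p)\le r_1$.
\end{lemma}

\begin{proof}
Let $V$ be the part of $\overline{H^+}\setminus Z$ where $|\theta-\theta(p)|<\delta$. It projects vertically onto a plane sector, and the fibers are segments of length $\pi$. Let $\mathcal G$ be the set of midpoints $q$ of these fibers such that $r(q)\ge r(p)/2$, $|\theta(q)-\theta(p)|\le\delta/2$, and the horizontal distance from $q$ to $p$ is at least $d+4$.

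Suppose $r(p)$ is large. Then $\mathcal G$ is connected, and the barriers $A(q)$ with $q\in\mathcal G$ lie in $V$ and miss $\partial T$. Their boundaries lie in $H$ and therefore miss $T$. When $r(q)$ is very large, $A(q)$ misses $T$. By the maximum principle, all these barriers miss $T$.

Let $x\in V$ be at horizontal distance $d+8$ from $p$. Move $q$ from the fiber of $x$ to horizontal distance $4$ from $x$. Then $q$ stays in $\mathcal G$, while $x$ passes from $\hat A(q)$ to its complement. So $x$ lies on one of the barriers, and $x\notin T$. The set of such $x$ separates $c$ from $\Gamma$ in $\overline{H^+}$. This contradicts the connectedness of $T$.
\end{proof}

\begin{lemma}\label{loops}
Let $S_i$ be spanning surfaces whose boundaries have uniformly bounded total curvature. Let $c_i$ be simple closed curves of bounded length in the interiors of the $S_i$. Suppose that $\length(c_i)\to0$ or that $\min_{c_i}r\to\infty$. Then $c_i$ bounds a disk in $S_i$ for all large $i$.
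\end{lemma}

\begin{proof}
Along a loop in $H^+$ that is nontrivial in $\pi_1(E)$, both $z$ and $\theta$ change by a nonzero multiple of $2h$. Hence $c_i$ is contractible in $E$ for large $i$. In case (A), $\pi_1(S_i)\to\pi_1(E)$ is injective, and we are done.

Consider case (B), and suppose the lemma fails. After passing to a subsequence, either $\min_{c_i}r\to\infty$ (the {\em far case}), or $r$ is bounded on the $c_i$ and $\length(c_i)\to0$ (the {\em near case}).

Suppose first that $c_i$ separates $S_i$. Then it bounds a torus with one hole, $T_i$, and $\pi_1(T_i)\to\pi_1(E)$ is onto. In the near case, $\area(T_i)\to0$ by (F1). But $z$ takes every value modulo $2h$ on $T_i$, so $T_i$ has a point at distance at least $h/2$ from $c_i$. This contradicts the monotonicity formula. In the far case, the preimage of $T_i$ in $\RR^3$ is connected. Its boundary consists of the lifts of $c_i$, which are spaced $2h$ apart in $\theta$. This contradicts Lemma~\ref{sweep}.

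So $c_i$ does not separate. Cut $S_i$ along $c_i$. The result is a planar surface whose three boundary curves are contractible in $E$. It therefore lifts to a compact surface $T_i\subset\RR^3$, bounded by a curve $\Gamma_i\subset P(\RR\times[0,h])$ and by two lifts of $c_i$. If these lifts differ by $\sigma_{2nh}$, then the image of $\pi_1(S_i)$ in $\ZZ$ is $n\ZZ$. Thus $n=\pm1$. Choose points $p_i$ and $p_i'=\sigma_{2h}p_i$ on the two lifts.

{\em The far case.} On $\Gamma_i\setminus Z$, the angle $\theta$ takes values in $J=[0,h]\cup[\pi,\pi+h]$. Let
\[
 \delta=\tfrac13\min\{h,\pi-3h\},
\]
which is positive because $h<\pi/3$. Two numbers that differ by $2h$ cannot both be within $\delta$ of $J$. So Lemma~\ref{sweep} applies to $T_i$ with $p=p_i$ or with $p=p_i'$, and gives a contradiction.

{\em The near case.} Either $z(p_i')\ge3h/2$ or $z(p_i)\le-h/2$. The half-turn about $Y_0$ interchanges these possibilities, so assume the first. Apply a screw motion $\sigma_s$ to bring $p_i'$ to height $0$. This preserves $H^+$. Now the only part of $\partial T_i$ in the halfspace $G=\{z>-h/2\}$ is the short loop $c_i'$ through $p_i'$. Since $z$ is harmonic,
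\begin{equation}\label{e:energy}
 \int_{T_i\cap G}|\nabla z|^2\le\int_{c_i'}(z+h/2)\longrightarrow0 .
\end{equation}

The areas of the $T_i$ are locally bounded. To see this, let $x=(0,0,1)$. By the extended monotonicity formula~\cite{EWW}, $\area(T_i\cap\BB(x,t))$ is at most $t^2/2$ times the length of the radial projection of $\partial T_i$ to the unit sphere about $x$. The two loops contribute $o(1)$ to that length, and $\Gamma_i$ contributes at most its total curvature~\cite{EWW}.

Let $\mu$ be a subsequential limit of the area measures on $G$. If $e$ is a horizontal unit vector, $\psi\in C_c^1(G)$, and $\nu$ is the unit normal, then the first variation formula gives
\[
 \Bigl|\int_{T_i}\bigl(D_e\psi-(\nu\cdot e)D_\nu\psi\bigr)\Bigr|\le\int_{c_i'}|\psi| .
\]
Since $|\nu\cdot e|\le|\nabla z|$, it follows from~\eqref{e:energy} that $\int D_e\psi\,d\mu=0$. So $\mu$ is invariant under horizontal translations. It is supported in $\overline{H^+}$, which contains no horizontal plane. Hence $\mu=0$.

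On the other hand, $T_i$ is connected, so it has a point at distance $h/4$ from $p_i'$. The ball of radius $h/8$ about that point contains area at least $\pi h^2/64$. Since the $p_i'$ are bounded, $\mu\ne0$, a contradiction.
\end{proof}

We say that a sequence of curves is {\em uniformly smooth} in a region if, in that region, their arclength parametrizations have bounded second and third derivatives and they have tubular neighborhoods of a fixed radius.

\begin{proposition}\label{curv}
Let $S_i$ be spanning surfaces whose boundaries have uniformly bounded total curvature, and let $x_i\in S_i$. If the curves $\partial S_i$ are uniformly smooth in balls of a fixed radius about the $x_i$, then the curvatures of $S_i$ at $x_i$ are bounded.
\end{proposition}

\begin{proof}
By the Gauss--Bonnet theorem, the $S_i$ have bounded total curvature. Suppose the proposition fails. Choose points that maximize the norm of the second fundamental form times the distance to the boundary of the ball, and rescale about them. A subsequence converges smoothly to a connected, complete, nonflat, embedded minimal surface $\Sigma\subset\RR^3$ of finite total curvature.

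Either $\partial\Sigma$ is empty, or it is a line and $\Sigma$ lies on one side of a plane through that line. In the second case, Schwarz reflection extends $\Sigma$ to a complete embedded surface without boundary. A nonflat, complete, embedded minimal surface of finite total curvature has a catenoidal end. Such an end has nonzero flux and contains no ray. So in both cases the interior of $\Sigma$ contains a simple closed curve with nonzero flux.

The corresponding curves in $S_i$ have lengths tending to $0$. By Lemma~\ref{loops}, they bound disks, so their lifts to $\RR^3$ have zero flux. This is a contradiction.
\end{proof}

\begin{corollary}\label{compact}
Suppose admissible domains $\Omega_i$ converge smoothly to an admissible domain $\Omega$, and let $S_i$ be a spanning surface for $\Omega_i$. Then a subsequence converges smoothly to a spanning surface for $\Omega$.
\end{corollary}

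\begin{proof}
By (F1) and Proposition~\ref{curv}, the $S_i$ lie in a compact set and have bounded area and curvature. So a subsequence converges smoothly to a minimal immersion of the same surface into $\overline{H^+}$. By (F2), its image is not contained in $H$. By the maximum principle, its interior lies in $H^+$. In particular, it has no double points near its boundary. For a limit of minimal embeddings, the set of interior double points is open and closed, again by the maximum principle. So that set is empty.
\end{proof}

\section{Surfaces that meet a barrier}

\stepcounter{theorem}\subsection{The existence result for smooth boundaries}

We need the following theorem on least-area surfaces. See~\cite{MY}, \cite[\S\S6--7]{FHS} and~\cite[\S6]{HS}.

\begin{theorem}[Meeks--Yau, Freedman--Hass--Scott, Hass--Scott]\label{least}
Let $W$ be a compact, orientable, irreducible Riemannian $3$-manifold whose boundary is piecewise smooth and mean convex, with interior angles less than $\pi$. Let $B\subset\partial W$ be a compact, connected, incompressible surface with smooth nonempty boundary. Then there is a surface of least area among those isotopic to $B$ with boundary fixed. Every such surface is smooth, embedded and minimal, and it either lies in $\partial W$ or meets $\partial W$ only in $\partial B$. Any two such surfaces coincide or have disjoint interiors.
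\end{theorem}

\begin{theorem}\label{exist}
Let $\Omega$ be an admissible domain, and let $A$ be a $\rho$-invariant barrier whose feet lie in the interior of $\Omega$. Then some spanning surface for $\Omega$ meets $A$.
\end{theorem}

\begin{proof}
\begin{claim}
Let $W$ be either $\overline{H^+}\cap\{r\le R'\}$ with $R'$ large, or $W(S)$ for a spanning surface $S$ for $\Omega$ that is disjoint from $A$. Then $W$ contains a stable spanning surface for $\Omega$.
\end{claim}

Let $B$ be the closure of $\partial W\setminus\Omega$. In both situations $\partial W$ is a torus, $B$ satisfies conditions (2) and (3) of Definition~\ref{def:span}, and $\hat A\subset W\setminus B$. Let $W'$ be the closure of $W\setminus\hat A$. It is mean convex, with interior angles less than $\pi$. Both $W$ and $W'$ are irreducible, since $E$ is irreducible and their complements are connected and unbounded.

We check that $B$ is incompressible in $W'$. In case (A), this holds because $\pi_1(B)$ injects into $\pi_1(E)$. In case (B), suppose there is a compressing disk, and perform surgery on $\partial W$ along it. The resulting component that contains $\Omega$ is a sphere. It bounds a ball in $W$, and that ball contains $\hat A$. Consider a loop that runs up the axis of $\hat A$ and returns through $\Omega$. It lies in the ball, so it is contractible in $E$. But along a lift, $z$ increases by $\pi$ on the first part and changes by at most $h$ on the second. So the lift is not closed, a contradiction.

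Let $S'\subset W'$ be the surface given by Theorem~\ref{least}. Because it is smooth, it can lie in $\partial W'$ only if $W=W(S)$ and $S'=S$. So its interior lies in $H^+$. The surface $\rho S'$ also has least area. If $\rho S'\ne S'$, the two have disjoint interiors, so one of the regions $W(S')$ and $\rho W(S')$ strictly contains the other. That is impossible, since their volumes are equal. Thus $S'$ is a stable spanning surface, and the claim is proved.

By Corollary~\ref{compact} and Proposition~\ref{parity}(1), it suffices to prove the theorem when no spanning surface for $\Omega$ has a nonzero $\rho$-invariant Jacobi field vanishing on the boundary. First eigenfunctions are $\rho$-invariant, so each spanning surface is then either strictly stable or unstable.

Spanning surfaces exist by the claim. By Corollary~\ref{compact}, there is one, $S$, for which $W(S)$ has least volume. By Proposition~\ref{parity}(2), $S$ is not strictly stable, so it is unstable. If $S$ missed $A$, the claim would give a stable spanning surface in $W(S)$. That surface would differ from $S$ and would enclose less volume. Hence $S$ meets $A$.
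\end{proof}

\stepcounter{theorem}\subsection{The existence result for $Q_R$}

\begin{proposition}\label{MR}
For all large $R$, there is a compact, $\rho$-invariant minimal surface $S_R$ with boundary $\partial Q_R$, smoothly embedded except at the vertices, with the following properties.
\begin{enumerate}
\item The interior of $S_R$ lies in $H^+$ and meets $A_R$. Its total curvature is bounded independently of $R$.
\item In case {\upshape(B)}, $S_R$ is a spanning surface. In case {\upshape(A)}, it is a smooth limit of spanning surfaces away from the vertices, and its interior is an annulus whose fundamental group maps isomorphically to $\pi_1(E)$.
\item $M_R=S_R\cup\rho_XS_R$ is an embedded, orientable surface of genus two with two boundary curves. Its interior is smooth and minimal.
\item $\rho$ has exactly six fixed points on $M_R$. At each of them, $M_R$ is orthogonal to $Y_0$ or $Y_1$.
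\end{enumerate}
\end{proposition}

\begin{proof}
In case (B), apply Theorem~\ref{exist} to $Q_R$ and $A_R$. The half-turns about the lines $X_n$ all induce $\rho_X$ on $E$, and they interchange the sides of $H$. So $M_R$ is embedded, with smooth interior, by Schwarz reflection. It consists of two tori with holes joined along two arcs. Hence $\chi(M_R)=-4$, and there are $3+3$ fixed points.

Now consider case (A). Each of the two disks of $Q_R$ is strictly stable, because the vertical component of the normal is a Jacobi field that vanishes only along $Z$. Points have zero capacity, so the first Dirichlet eigenvalue of the $\eps$-neighborhood of $Q_R$ in $H$ tends to that of the two disks as $\eps\to0$; compare~\cite[Lemma~3.8]{HW08}. Thus there are admissible domains $\Omega_\eps$ decreasing to $Q_R$. We choose them with boundaries that converge smoothly away from the vertices and that have total curvature bounded independently of $\eps$ and $R$. We also arrange that each sufficiently small ball about a vertex meets $\partial\Omega_\eps$ in two arcs when $\eps$ is small.

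Let $S^\eps$ be a spanning surface for $\Omega_\eps$ that meets $A_R$. By (F1) and Proposition~\ref{curv}, a subsequence converges smoothly, away from the vertices, to a properly immersed minimal surface $S_R$. Its boundary covers $\partial Q_R$ once. Every component has boundary, by (F1).

A component with an interior point in $H$ lies in $H$. Being bounded, it is one of the two disks of $Q_R$. By symmetry, we would then have $S_R=Q_R$, contrary to (F2). So the interior of $S_R$ lies in $H^+$. As in Corollary~\ref{compact}, $S_R$ is embedded and has multiplicity one. We now add the vertices to it.

Since $\rho_Z=\rho_X\rho$, Schwarz reflection shows that $M_R$ is smooth along $Z$ and along the horizontal segments, except possibly at the vertices. Near a vertex it is embedded, with finite area and finite total curvature. So the singularity is removable~\cite{CS,W87a}.

Let $\BB$ be a ball of small radius $\delta$ about a vertex. Then $S_R\cap\BB$ consists of two opposite quarters of the disk $M_R\cap\BB$. For small $\eps$, the two arcs of $S^\eps\cap\partial\BB$ and the two arcs of $\partial S^\eps\cap\BB$ form either one closed curve or two. Which of these occurs does not depend on $\delta$. Each such curve is contractible in $E$, so it bounds a disk in $S^\eps$. That disk lies in $\BB$ by the convex hull property.

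Suppose there is one curve. Its disk meets both boundary components of the annulus $S^\eps$, so the rest of $S^\eps$ is a disk $D$. Lift $D$ to $\RR^3$. After a screw motion, $\partial D$ lies within $2\delta$ of $H\cap\{|z|\le h\}$. Since $h<\pi/2$, we may assume that
\[
 |z|\le h+2\delta<\pi/2 \quad\text{on } D.
\]
In the slab $|z|<\pi/2$, the level sets of $y-x\tan z$ are translates of a piece of $H$. By the maximum principle, $|y-x\tan z|\le C(R)\,\delta$ on $D$. Letting $\eps\to0$ and then $\delta\to0$ gives $S_R\subset H$, a contradiction.

So at each vertex there are two curves, and $S^\eps\cap\BB$ is a pair of disjoint disks interchanged by $\rho$. Thus no topology is lost at the vertices, which proves (2). Moreover, the two fixed points of $S^\eps$ stay outside these balls. Their limits, the images of those limits under $\rho_X$, and the two vertices are the six fixed points of $M_R$. The surface $M_R$ consists of two open annuli and a graph with six vertices and ten edges. Hence $\chi(M_R)=-4$.

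In both cases, $M_R$ has two boundary curves, one in each half of $H\setminus Z$. Let $W$ be the region between $Q_R$ and $S_R$. Then $M_R$ is part of the boundary of the region $\overline{H^+\setminus W}\cup\rho_XW$, so it is orientable. Therefore its genus is two. The bound on total curvature follows from the Gauss--Bonnet theorem.
\end{proof}

\section{Uniform estimates}

\begin{proposition}\label{unif}
The curvature of $M_R$ is bounded independently of $R$.
\end{proposition}

\begin{proof}
Outside any fixed neighborhood of the vertices, this follows from Proposition~\ref{curv}. Suppose that the curvature blows up near a vertex in case (A). Rescaling $M_R$ gives a nonflat, complete, embedded minimal surface of finite total curvature. The segments of $M_R\cap H$ converge to at most two lines in it. A curve far out on a catenoidal end misses those lines and has nonzero flux. The corresponding short curves lie in the interior of $S_R$ or of $\rho_XS_R$. They bound disks by Proposition~\ref{MR}(2), a contradiction.
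\end{proof}

\begin{proposition}\label{fixed}
The fixed points of $\rho$ on $M_R$ lie in a compact set independent of $R$.
\end{proposition}

\begin{proof}
Suppose instead that, along a sequence $R\to\infty$, there are points $p_R\in S_R\cap Y_j$ with $r(p_R)\to\infty$. Lift to $\RR^3$, apply $\sigma_{-z_j}$, and translate along $Y$ to bring $p_R$ to the origin. The part of $H^+$ around $p_R$ converges to the slab $|z|<\pi/2$. By~\eqref{e:arith}, the straight parts of $\partial S_R$ and the rounded corners on its two faces move off to infinity.

By Proposition~\ref{unif}, a subsequence of the pointed surfaces $(S_R,p_R)$ converges smoothly to a connected, complete, embedded minimal surface $\Sigma$ in the closed slab. It has finite total curvature, because intrinsic balls of fixed radius about $p_R$ in the lift eventually project injectively to $E$. It is $\rho_Y$-invariant, and its tangent plane at the origin is vertical.

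A complete minimal surface of finite total curvature without boundary is parabolic. If it lies in a horizontal slab, it is therefore a horizontal plane. Hence $\partial\Sigma\ne\emptyset$. It follows that $Y_j$ is the line on which $A_R$ is centered, and we may assume that $R-r(p_R)\to b<\infty$. So $\Sigma$ lies in the half-slab
\[
 U=\{y\le b,\ |z|\le\pi/2\}.
\]
By symmetry, $\partial\Sigma$ consists of both edges of $U$.

Every simple closed curve in the interior of $\Sigma$ is a limit of curves that bound disks in $S_R$. This follows from Lemma~\ref{loops} in case (B), and from Proposition~\ref{MR}(2) in case (A). Those disks have bounded area and curvature, so they converge to a disk in $\Sigma$. Thus $\Sigma$ is simply connected. It is also proper, by (F3) applied to its extension by repeated reflection. By~\cite[Proposition~5.13]{HW08}, a simply connected, properly embedded minimal surface in a half-slab, bounded by the two edges, is the flat strip between them. Hence $\Sigma=U\cap\{y=b\}$.

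Now choose $x_R\in S_R\cap A_R$. In the present coordinates, a subsequence converges to a point $x$ with $y(x)\le b-7$. The pointed limit of $(S_R,x_R)$ lies in $U$, so it is not a plane. It therefore has boundary, which lies on the edges of $U$. Only one sheet of $S_R$ is attached to each boundary arc, so this limit is $\Sigma$. But $x\notin\Sigma$, a contradiction.
\end{proof}

\section{The main theorems}

\begin{proof}[Proof of Theorems~\ref{thm:first} and~\ref{thm:second}]
It suffices to prove Theorem~\ref{thm:second}.

{\em Step 1: the limit surface.}
By Proposition~\ref{unif}, the preimages in $\RR^3$ of the $M_R$ converge, along a sequence $R\to\infty$, to a minimal lamination of bounded curvature. Its leaves are proper by (F3), and each line $X_n$ lies in a leaf. By Proposition~\ref{fixed}, we may assume that the fixed points converge.

Let $N$ be the leaf through one of the limit points. Its tangent plane there is vertical. A vertical plane crosses $X_0$ or $X_1$ transversely, so $N$ is not a plane. By the strong halfspace theorem~\cite{HM}, $N$ is the only leaf. The convergence has multiplicity one, since otherwise the universal cover of $N$ would carry a positive Jacobi field and $N$ would be flat~\cite{FCS}.

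Thus $M=N/\sigma_{2h}$ is connected, orientable and properly embedded, and it has finite total curvature. By smooth convergence, $\rho$ preserves its orientation and has six fixed points on it. Since $\rho$ has only two fixed points on $H/\sigma_{2h}$, we have $N\ne H$.

The set $N\cap H$ contains the lines listed in the theorem. Near any other point of $N\cap H$ there would be a point of transverse intersection, and that intersection would persist in $M_R$. So $N\cap H$ is as asserted.

{\em Step 2: topology and conformal type.}
By Huber's theorem~\cite{Hu}, $M$ is conformally a compact surface with finitely many punctures. A nontrivial holomorphic involution of a compact surface of genus $g$ has at most $2g+2$ fixed points. So the genus of $M$ is at least two. Compact subsets of $M$ embed in $M_R$, so the genus is exactly two. It follows that $\rho$ fixes no puncture, and hence that the number of ends is even.

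Choose a compact subsurface $K\subset M$ that contains $M\cap\{r\le1\}$ and whose complement consists of annular ends. Let $K_R$ be the corresponding part of $M_R$. Since $K_R$ has genus two, each component of $M_R\setminus K_R$ is planar and is attached to $K_R$ along a single curve. For large $R$, each component contains a boundary curve of $M_R$, since otherwise $r$ would have an interior maximum on it. Therefore $M$ has exactly two ends, and each component is an annulus containing one boundary curve of $M_R$.

{\em Step 3: the ends.}
Consider the annulus that contains the boundary curve in $P(\{u>0\})$. It misses $Z$, and its core generates $\pi_1(E)$. Outside a fixed cylinder, it contains the segments of $M_R$ on the rays $P((0,\infty)\times\{nh\})$, but none of the opposite segments. Let $\theta$ now denote the polar angle modulo $2\pi$. On this annulus, $\theta-z$ has a real-valued branch that vanishes on the boundary curve and on those segments.

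So the corresponding end of $M$ has connected preimage $\mathcal E$ in $\RR^3$. The surface $\mathcal E$ contains the tails of all those rays, and it carries a $\sigma_{2h}$-invariant branch $\phi$ of $\theta-z$ that vanishes on them. Far out, $\mathcal E$ meets $H$ only in those rays. Hence $0<|\phi|<\pi$ at its other far points.

By Meeks and Rosenberg~\cite{MR}, each end of a properly embedded minimal surface of finite total curvature in $E$ is asymptotic to a plane, is asymptotic to a flat vertical annulus, or is of helicoidal type. In the last case its tangent planes become horizontal at infinity. The first two cases are impossible here, since $\mathcal E$ contains nonparallel horizontal rays at different heights.

So for large $r$, $\mathcal E$ is a multigraph
\[
 z=f(r,\theta)=\theta-\phi(r,\theta),\qquad\theta\in\RR,
\]
with $Df\to0$ as $r\to\infty$. As $\lambda\to\infty$, the functions $f(\lambda r,\theta)$ are locally bounded and satisfy linear elliptic equations that converge to Laplace's equation. Hence every subsequential limit of $\phi(\lambda r,\theta)$ is a bounded harmonic function of $(\log r,\theta)\in\RR^2$. It is constant, and it vanishes where $\theta=0$. Thus $\phi\to0$ as $r\to\infty$, and this end is asymptotic to one end of $H/\sigma_{2h}$. Applying $\rho$ gives the other end.

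{\em Step 4: the period.}
Suppose $\sigma_sN=N$ with $0<s<2h$. Then $\sigma_s$ preserves $N\cap H$, so $s=h$. Hence $\phi(r,\theta+h)=\phi(r,\theta)$ for large $r$. Reflection in $X$ gives $\phi(r,-\theta)=-\phi(r,\theta)$. Together these give $\phi(r,h/2)=0$, contrary to Step~3. So $h(N)=h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:third}]
Suppose $h=h(N)\le\pi/2$. The half-turn $\rho_{X_n}=\sigma_{2nh}\rho_X$ preserves $N$ and interchanges its two sides. Hence $X_n\subset N$ for all $n$.

Let $T$ be the torus obtained by filling in the punctures of $N/\sigma_{2h}$. The lines $X_0$, $X_1$ and the two punctures form a simple closed curve $C\subset T$. It is fixed pointwise by an antiholomorphic involution, so it is a closed geodesic of the flat metric. Thus $T\setminus C$ is an annulus. The height differential $dz+i\,dz^*$ has simple poles at the two helicoidal ends~\cite{MR}, so it has two zeros, counting multiplicity.

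By~\cite[Theorem~3.5]{HW09}, stated in the introduction, the level set $N\cap\{z=nh\}$ contains points off $X_n$ for $n=0,1$. Near infinity this level set is just $X_n$. Consider its part in one of the open halfplanes bounded by $X_n$. This part is a nonempty finite graph whose vertices have positive even valence. If it contains no closed curve, then at least two of its branches end on $X_n$. In that case the height differential has at least two zeros on $X_n$, counting multiplicity. This cannot happen for both $n=0$ and $n=1$.

So one of the two levels contains a simple closed curve $\gamma$ that misses the line, together with its mirror image $\gamma'$. Neither bounds a disk in $T\setminus C$, since such a disk would be flat. Thus they bound a compact annulus in $T\setminus C$, invariant under $\rho_X$. It lifts to a compact annulus $\Sigma\subset N$ that misses all the lines $X_m$ and that is invariant under one of the half-turns $\rho_{X_m}$.

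On $\Sigma$, the nonconstant harmonic function $z$ is constant on each boundary curve. So each of its level sets is a single closed curve. The one at height $mh$ is invariant under reflection in $X_m$, and therefore meets $X_m$. This is a contradiction.
\end{proof}

\appendix
\section{The parity argument}

This appendix proves the proposition used in Theorem~\ref{exist}.

\begin{proposition}\label{parity}
Let $\Omega$ be an admissible domain.
\begin{enumerate}
\item $\Omega$ is a smooth limit of admissible domains for which no spanning surface has a nonzero $\rho$-invariant Jacobi field vanishing on the boundary.
\item If $S$ is a strictly stable spanning surface for $\Omega$, then $W(S)$ contains another spanning surface for $\Omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal C$ be the space of admissible domains that lie in the interior of $\Omega$, now allowing boundaries of class $C^{4,\alpha}$. Let $\mathcal M$ be the space of pairs $(\Omega',S')$, where $\Omega'\in\mathcal C$ and $S'$ is a spanning surface for $\Omega'$. Every spanning surface meets $H$ transversely, by the boundary maximum principle. So having interior in $H^+$ is an open condition.

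We use White's structure theorem~\cite{W87b}, in the form for boundaries that vary in a fixed surface~\cite{W89}. It says that $\mathcal M$ is a Banach manifold and that the projection $\Pi:\mathcal M\to\mathcal C$ is Fredholm of index $0$. The kernel of $D\Pi$ consists of the Jacobi fields that vanish on the boundary. Here, as in~\cite{HW08,HWn}, all function spaces are restricted to their $\rho$-invariant elements.

The map $\Pi$ is proper by Corollary~\ref{compact}. By the Sard--Smale theorem~\cite{S}, its regular values are open and dense. This proves (1). Moreover, for any open and closed subset $\mathcal M'\subset\mathcal M$, the number of preimages in $\mathcal M'$ of a regular value is constant modulo $2$ on each component of $\mathcal C$.

To prove (2), let $\mathcal M'$ be the set of pairs with $S'\subset W(S)$. It is closed. It is also open, since such an $S'$ is disjoint from $S$ by the maximum principle.

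Choose a smooth path $\Omega_t$, $0\le t\le1$, with $\Omega_0=\Omega$ and with $\Omega_t\in\mathcal C$ for $t>0$. We require that the boundary initially move inward with positive speed, and that $\Omega_1\subset\{r\le\eps\}$. To get such a path, shrink toward $Z$ in case (A), and toward the fixed point $(0,0,h/2)$ in case (B). A thin strip of $H$ about $Z$ is strictly stable. So by (F1) and (F2), $\Omega_1$ has no spanning surface if $\eps$ is small.

Suppose $S$ is the only spanning surface for $\Omega$ in $W(S)$. By the implicit function theorem, for small $t$ there is a unique spanning surface $S_t$ for $\Omega_t$ near $S$, and it is strictly stable. The normal component of the initial velocity of $S_t$ is a Jacobi field that points into $W(S)$ along $\partial S$. By strict stability, it points into $W(S)$ everywhere. So $S_t\subset W(S)$ for small $t>0$.

By Corollary~\ref{compact}, $W(S)$ contains no other spanning surface for $\Omega_t$ when $t$ is small. Thus $\Omega_t$ is a regular value of $\Pi|\mathcal M'$ with exactly one preimage, whereas $\Omega_1$ has none. This contradicts the invariance modulo $2$.
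\end{proof}

\end{document}
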